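\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[title]{appendix}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}
\title{Non-uniqueness for the 2D hyper-dissipative Navier-Stokes equations: the optimal viscosity exponent and the whole super-critical regime}
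\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We study square integrable weak solutions of the unforced Navier-Stokes equations on $\T^2$ with dissipation $(-\Delta)^\alpha$. Du and Li proved non-uniqueness for $1\le\alpha<\frac32$, in a family of spaces $L^\gamma_tW^{s,p}_x$ that meets the generalized Lady\v{z}enskaya-Prodi-Serrin condition at two endpoints. We show that the exact threshold is $\alpha=2$. For $1<\alpha<2$, uniqueness fails for every $L^2$ datum, in a strictly larger family of spaces. For $\alpha\ge2$, every weak solution with $L^2$ datum is the Leray-Hopf solution. Moreover, for every $1\le\alpha<2$ we find a datum with one critical singularity and a continuum of solutions, each lying in \emph{all} super-critical spaces $L^\gamma_tW^{s,p}_x$. This datum has infinite energy. For $\alpha$ close to $2$, we obtain non-uniqueness in all super-critical spaces from every smooth datum.

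\tableofcontents

\section{Introduction and main results}

\subsection{Background.}
Let $\T^2=\R^2/\mathbb Z^2$ and $\alpha\ge1$. This paper concerns the system
\begin{equation}\label{NS}
\partial_tu+(-\Delta)^\alpha u+\operatorname{div}(u\otimes u)+\nabla\mathsf P=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0
\end{equation}
on $[0,T]\times\T^2$. Its scaling is $u\mapsto\ell^{2\alpha-1}u(\ell^{2\alpha}t,\ell x)$. For $\gamma,p\in[1,\infty]$ put
\[
\sigma=\sigma(s,\gamma,p):=\frac{2\alpha}\gamma+\frac2p-(2\alpha-1+s),\qquad \kappa:=4-2\alpha .
\]
The generalized Lady\v{z}enskaya-Prodi-Serrin (gLPS) condition is $\sigma=0$. The space $L^\gamma_tW^{s,p}_x$, $s\ge0$, is \emph{super-critical} if $\sigma>0$. Note that $\sigma(0,2,2)=\kappa/2$.

\subsection{Summary of existence and uniqueness results.}
Every divergence-free $u_0\in L^2$ has a unique Leray-Hopf solution $u_L\in C_tL^2_x$ \cite{Lions}. It is smooth for $t>0$, and up to $t=0$ if $u_0$ is smooth. Without the energy inequality, uniqueness is known under integrability assumptions \cite{FJR,LM,DL}. For instance, if $2<\gamma<\infty$, $p\ge2$ and $\sigma(0,\gamma,p)\le0$, the bilinear estimate of \cite{FJR} adapts to show that there is at most one solution in $L^\gamma_tL^p_x$. That argument does not use the regularity of the datum.

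\subsection{Statement of the problem.}
For $\alpha=1$, Cheskidov and Luo proved non-uniqueness in $L^\gamma_tL^\infty_x$, $\gamma<2$ \cite{CL22}, and in $C_tL^p_x$, $p<2$ \cite{CL23}. Following the 3D work of Li, Qu, Zeng and Zhang \cite{LQZZ}, Du and Li \cite[Theorem 1.2]{DL} (see also \cite{LT}) treated the range
\begin{equation}\label{old}
1\le\alpha<\tfrac32,\qquad \sigma>\frac{\kappa}{\max\{\gamma,p\}} .
\end{equation}
This is the union of their regimes $\mathcal A_1=\{\sigma>\kappa/\gamma\}$ and $\mathcal A_2=\{\sigma>\kappa/p\}$.

Later work has gone in other directions. The frequency cascades of \cite{CP,CDP,MNY} reach the critical rate in $L^\infty_x$ for $\alpha=1$. The results of \cite{CH,CLY} hold for arbitrarily large $\alpha$, but for solutions that need not be square integrable. With an external force, 2D non-uniqueness below the Lady\v{z}enskaya-Prodi-Serrin class is proved in \cite{MS}. In 3D, unforced Leray-Hopf solutions are non-unique \cite{HWY,HQSZ}. For unforced 2D flows with a point singularity of critical size there is numerical evidence \cite{AGKR}. We address two questions about \eqref{NS} that these works leave open.

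\begin{Question}\label{Q1}
For which $\alpha$ are weak solutions in $L^2_{t,x}$ non-unique?
\end{Question}
\begin{Question}\label{Q2}
Does uniqueness fail in every super-critical space $L^\gamma_tW^{s,p}_x$?
\end{Question}
For data in $L^2$, Question \ref{Q2} is posed in \cite{DL}.

\subsection{Convex integration and instability techniques.}
In intermittent convex integration \cite{BV,CL22,DL}, the dissipation of each building block is an error term, and this is where $\alpha<\frac32$ is needed. Our blocks are instead small exact solutions of the viscous equations. The far field of such a solution is governed by the space-time integral of $u\otimes u$ (compare \cite{MiS}). This integral can make the stress seen at long range slightly larger than the stress that created the solution. We iterate this fixed gain. The errors are impulsive forces, as in Shnirelman's construction \cite{Shn}. Between impulses we solve the equations exactly, as in the gluing method \cite{Isett,BCV}.

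For Question \ref{Q2} we follow the instability scenario of Jia and \v{S}ver\'ak \cite{JS}, with the large amplitude limit of Vishik \cite{Vishik} and Albritton, Bru\'e and Colombo \cite{ABC}. Whether this limit can be used without a force is asked in \cite{BC}. Our observation is that a circular flow oscillating in $\log|x|$ needs no force, is discretely self-similar, and is unstable at all times. Locally it resembles a Kolmogorov flow, whose long-wave instability goes back to \cite{MeS}.

\subsection{Notations.}
We identify a vector $u$ with $u_1+iu_2$, and a symmetric traceless matrix with first row $(a,b)$ with $a+ib$. The traceless part of $u\otimes u$ is then $u^2/2$. Let $\mathbb P$ be the Leray projection, $A=(-\Delta)^\alpha$ and $\cD=\frac12\mathbb P\operatorname{div}$. Then \eqref{NS} reads
\[
\partial_tu+Au+\cD(u^2)=0 .
\]
Periodic functions are viewed as functions on $\R^2$, and their norms are taken over one period. Let $G_t$ and $K_t$ be the kernels on $\R^2$ of $e^{-tA}$ and $e^{-tA}\cD$. The values of $K_t$ are real-linear maps of $\mathbb C$. Covariance under rotations and reflections says that, for $c\in\mathbb C$ and $|\omega|=1$,
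\begin{equation}\label{sym}
K_t(\omega x)(\omega^2c)=\omega K_t(x)c,\qquad K_t(\bar x)\bar c=\overline{K_t(x)c}.
\end{equation}
In particular $K_t(ix)c=-iK_t(x)c$. For $z=(t,x)$ we write
\[
\cS F(t)=\int_0^tK_{t-s}*F(s)\,ds,\qquad \|z\|=|t|^{\frac1{2\alpha}}+|x|,\qquad k(z)=\|z\|^{-3},\qquad \varpi(x)=(1+|x|)^{-3}.
\]
Finally, $x^\perp=(-x_2,x_1)$, $\hat f(\xi)=\int fe^{-ix\cdot\xi}dx$, and $\varphi$ is the polar angle of $\xi$.

\subsection{Main results.}
\begin{Definition}[Weak solution]
Let $u_0$ be a divergence-free distribution on $\T^2$. A weak solution of \eqref{NS} is a field $u\in L^2([0,T]\times\T^2)$ such that $u=e^{-tA}u_0-\cS(u^2)$.
\end{Definition}
Taking Fourier coefficients shows that this is the usual distributional formulation. For $u_0\in L^2$ it is the notion used in \cite{DL}.

\begin{Theorem}[Main theorem]\label{main}
Let $1<\alpha<2$ and $\eta>0$. Let $s\ge0$ and $\gamma,p\in[1,\infty]$ satisfy
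\begin{equation}\label{new}
\sigma>0,\qquad \sigma\ge\frac\kappa{\max\{\gamma,p\}} .
\end{equation}
There is $\beta>0$ such that, for every smooth, divergence-free, mean-free field $\tilde u$ on $[0,T]\times\T^2$ and every $\varepsilon_*>0$, there are a field $u$ and a compact set $\mathscr B\subset(0,T)$ with the following properties.

$(i)$ $u$ is a mean-free weak solution with datum $\tilde u(0)$.

$(ii)$ $u\in H^\beta_{t,x}\cap L^\gamma_tW^{s+\beta,p}_x$, and $u$ is smooth for $t\notin\mathscr B$. If $\gamma>p$, then also $u\in C_tB^{s'}_{p',1}$ for all $p'\in[1,\infty]$ and $s'<\frac2{p'}+1-2\alpha$.

$(iii)$ The Hausdorff dimension of $\mathscr B$ is at most $\eta$ if $\gamma\le p$, and at most $\frac{2-\alpha}\alpha+\eta$ if $\gamma>p$.

$(iv)$ The temporal support of $u$ lies within distance $\varepsilon_*$ of that of $\tilde u$.

$(v)$ $\|u-\tilde u\|_{L^1_tL^2_x}\le\varepsilon_*$. If both inequalities in \eqref{new} are strict, then also $\|u-\tilde u\|_{L^\gamma_tW^{s,p}_x}\le\varepsilon_*$.
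\end{Theorem}

\begin{Corollary}[Strong non-uniqueness]\label{cor}
Let $1<\alpha<2$ and assume \eqref{new}. Every divergence-free $u_0\in L^2$ has infinitely many weak solutions $u$ with $u-u_L\in L^\gamma_tW^{s+\beta,p}_x$.
\end{Corollary}

\begin{Theorem}[Uniqueness for $\alpha\ge2$]\label{uniq}
If $\alpha\ge2$ and $u_0\in L^2$, then $u_L$ is the only weak solution.
\end{Theorem}

\begin{Theorem}[The whole super-critical regime]\label{whole}
Let $\mathbb X$ be the intersection of all super-critical spaces $L^\gamma_tW^{s,p}_x$.

$(a)$ Let $1\le\alpha<2$. Let $\chi$ be smooth, with $\chi=1$ on $[0,\frac18]$ and $\chi=0$ on $[\frac14,\infty)$. There are $n,\mathsf M>0$ such that the datum
\[
u_0(x)=\mathsf M\,\chi(|x|)\,|x|^{-2\alpha}\cos(n\log|x|)\,x^\perp,\qquad x\in[-\tfrac12,\tfrac12)^2,
\]
understood as a principal value if $\alpha\ge\frac32$, has a continuum of weak solutions in $\mathbb X$. They are smooth for $t>0$ and satisfy $|u(t,x)|\le C(t^{1/2\alpha}+|x|)^{1-2\alpha}$ on this square.

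$(b)$ There is $\alpha_0<2$ such that the following holds for $\alpha_0<\alpha<2$. For every divergence-free $u_0\in L^2$ and every $t_*\in(0,T)$ there is a weak solution $u$ with $u-u_L\in\mathbb X$. It equals $u_L$ on $[0,t_*]$ and is smooth for $t>t_*$, and $\|u(t)\|_{L^\infty}$ is comparable to $(t-t_*)^{\frac1{2\alpha}-1}$ as $t\downarrow t_*$.
\end{Theorem}

\subsection{Comments on main results.}
{\bf (1) The optimal viscosity exponent.} Corollary \ref{cor} and Theorem \ref{uniq}, with \cite{CL22} for $\alpha=1$, answer Question \ref{Q1}: weak solutions with $L^2$ data are unique exactly when $\alpha\ge2$. For $1<\alpha<\frac32$, Theorem \ref{main} reaches and crosses the borderline of \eqref{old} at each of its super-critical points. The restriction in $(v)$ cannot be dropped, since the set of weak solutions with a given datum is closed in $L^2_{t,x}$.

{\bf (2) The threshold $\alpha=2$.} Here $L^2_{t,x}$ is critical and the nonlinearity is only integrable. In comparable situations the semilinear heat equation loses uniqueness \cite{NiS}. Our proof combines duality, as in \cite{LM}, with an angular cancellation in the spirit of Delort \cite{Delort}.

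{\bf (3) Sharpness of the gLPS condition.} Theorem \ref{whole}$(a)$ answers Question \ref{Q2} for all $1\le\alpha<2$, provided one singular point is allowed in the datum. For the classical equations the datum lies in $L^{2,\infty}$ and the solutions lie in $L^p_{t,x}$ for all $p<4$, whereas $L^4_{t,x}$ is a uniqueness class. Part $(b)$ answers the question for smooth data when $\alpha$ is near $2$. It rests on a self-similar solution with zero datum, an analogue of the solution of Haraux and Weissler \cite{HW}.

{\bf (4) What is not proved.} For data in $L^2$ and $1\le\alpha\le\alpha_0$, we do not settle Question \ref{Q2} in the whole super-critical regime. The constants $\alpha_0$ and $\beta$ are not computed. Theorem \ref{main} excludes $\alpha=1$, and for $\gamma>p$ its dimension bound is weaker than the one in \cite{DL}.

Section \ref{S2} states the main iteration, which is proved in Sections \ref{S3} and \ref{S4}. Section \ref{S5} is independent of them and prepares Theorem \ref{whole}. Section \ref{S6} concludes the proofs of non-uniqueness. Appendix \ref{AppA} collects elementary estimates, and Appendix \ref{AppB} proves Theorem \ref{uniq}.

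\section{Main iteration}\label{S2}
In Sections \ref{S2}--\ref{S4} we assume $1<\alpha<2$, so that $0<\kappa<2<2\alpha$.

A \emph{piecewise solution} is a right-continuous field $u$ with finitely many jump times $t_*$. Between these times it solves \eqref{NS} and is smooth up to the endpoints. Each jump comes with a smooth stress $R:\T^2\to\mathbb C$ such that $u(t_*)-u(t_*-)=\cD R$. Thus
\begin{equation}\label{NSR}
\partial_tu+Au+\cD(u^2)=\sum_{\rm jumps}\delta_{t_*}(t)\,\cD R .
\end{equation}
Jumps with $R=0$ are discarded. For $\ell\in2^{-\mathbb N}$, the \emph{zoom} of a jump at scale $\ell$ is
\[
u^\ell(t,x)=\ell^{2\alpha-1}u(t_*+\ell^{2\alpha}t,\ell x),\qquad R^\ell(x)=\ell^{2\alpha-2}R(\ell x).
\]

\begin{Definition}[Well-preparedness]
Fix parameters $\delta,\nu,\theta$ and $(M_j)_{j\ge1}$. A jump is well-prepared at scale $\ell$ if its interval $I=[t_*,t_*+2\ell^{2\alpha}]$ lies in $(0,T)$ and contains no other jump time, and
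\[
|R^\ell|\le\delta,\qquad |u^\ell|\le\delta\ \text{ for }t\in[0,2],\qquad |u^\ell(0-)|\le1,\qquad |\nabla^ju^\ell(0\pm)|\le M_j\quad(j\ge1).
\]
Its cost is
\[
\cC=\sum_Q\Big(\|R^\ell\|_{L^1(Q)}+\nu\|R^\ell\|_{L^1(Q)}^\theta\Big),
\]
where $Q$ runs over the unit lattice squares in one period of $R^\ell$.
\end{Definition}
The cost is subadditive in $R$, and $\|R\|_{L^1}\le\ell^\kappa\cC$. Its second term penalizes a stress that is spread too thinly to be represented by building blocks of a fixed size.

\begin{Proposition}[Main iteration]\label{iter}
There are $q\in(0,1)$ and $C_*,\delta_*,M_j^*>0$, depending only on $\alpha$, with the following property. Given $\theta\in[\frac34,1)$ and $\delta\in(0,\delta_*]$, there are $\nu\in(0,1]$, $\cC_0\ge1$ and $\lambda_0$ such that the following holds for every power $\lambda\ge\lambda_0$ of $2$ and all $M_j\ge M_j^*$.

A well-prepared jump with scale $\ell$, interval $I$ and cost $\cC$ can be removed by adding to $u$ a field $w=\cD\Psi$ supported in $I$. This creates $J$ well-prepared jumps at scale $\ell/\lambda$, with costs $\cC_1,\dots,\cC_J$, and one at scale $\ell/2$, with cost $\cC'$. Their intervals are disjoint and lie in $I$, and
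\begin{gather}
\sum_{j=1}^J\cC_j\le q\lambda^\kappa\cC,\qquad \cC'\le C_*\delta^{3/4}\cC,\label{costs}\\
\|\Psi(t)\|_{L^1}\le C_*\ell^\kappa\cC,\qquad \|\nabla^jw(t)\|_{L^\infty}\le C_j\ell^{1-2\alpha-j}\quad(j\ge0).\label{sizes}
\end{gather}
The constants $C_j$ depend only on the parameters. We can arrange either of the following:

{\rm(I)} $J=1$;

{\rm(II)} if $\cC\le\cC_0$, then $J\le3\lambda^\kappa$ and $\cC_j\le\cC_0$ for $1\le j\le J$.
\end{Proposition}

\section{Velocity perturbations}\label{S3}
We prove Proposition \ref{iter} in the zoomed variables and write $u,R$ for $u^\ell,R^\ell$. In this section and the next, $C$ depends only on $\alpha$.

\subsection{Building blocks.}
\begin{Lemma}\label{seed}
There are $b>0$ and a nonnegative $g\in C_c^\infty(B_1)$ with $\int g=1$ such that, for small $c\ge0$, the equation $W^c=cK_t*g-\cS((W^c)^2)$ has a solution on $(0,\infty)\times\R^2$ with $|W^c(z)|\le Cc(1+\|z\|)^{-3}$. The quantity
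\[
\Gamma(c):=c-\int_0^\infty\!\!\int_{\R^2}(W^c)^2\,dx\,dt
\]
is real and continuous in $c$, and $\Gamma(c)=c+bc^2+O(c^3)$.
\end{Lemma}
\pf For real $g$, the vector field $K_t*g$ has Fourier transform $-\frac i2\sin2\varphi\,e^{-t|\xi|^{2\alpha}}\hat g\,\xi^\perp$. By Plancherel's theorem,
\[
b:=-\re\int_0^\infty\!\!\int(K_t*g)^2=\frac1{32\pi^2}\int|\xi|^{2-2\alpha}\sin^22\varphi\,\cos2\varphi\,|\hat g|^2\,d\xi .
\]
Since $\alpha<2$, this is continuous in $g\in L^1\cap L^2$. It is positive for the Gaussian with $|\hat g|^2=e^{-|\xi|^2(3-\cos2\varphi)}$. Truncating, normalizing and dilating this Gaussian gives $g\in C_c^\infty(B_1)$, even in $x_2$, with $b>0$.

Lemma \ref{kernel} gives $|K_t*g|\le C(1+\|z\|)^{-3}$. Balls of radius $\rho$ for $\|\cdot\|$ have volume $C\rho^{2+2\alpha}$, and $3<2+2\alpha<6$. Hence
\[
\int_{\R^3}k(z-y)(1+\|y\|)^{-6}dy\le C(1+\|z\|)^{-3}.
\]
The contraction principle yields $W^c=cK_t*g+O(c^2(1+\|z\|)^{-3})$, depending continuously on $c$. By \eqref{sym}, $W^c(t,\bar x)=\overline{W^c(t,x)}$, so $\Gamma$ is real. \done

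Fix a small $\epsilon=\epsilon(\alpha)>0$. Then $\Gamma(c)\ge c$ on $[0,\epsilon]$, and $q_0:=\epsilon/\Gamma(\epsilon)<1$. Fix $q_0<q_1<q<1$ and let $\delta_*\ll\epsilon$.

\subsection{Discretization of the stress.}
Choose $h\in[\delta/2,\delta]$ with $1/h\in\mathbb N$. Choose $\Theta\ge1$ such that $\Theta^{2-2\alpha}/\delta$ is a sufficiently small constant. Put
\[
r=\Theta/\lambda,\qquad \varsigma=\tfrac18(\epsilon r^\kappa/\delta)^{1/2}.
\]
Because $0<\kappa<2<2\alpha$, for large $\lambda$ we have
\begin{equation}\label{param}
4r\le\varsigma\le h/8,\qquad r^\kappa h^{-3}\le\delta,\qquad 11\lambda^{\kappa-2\alpha}\le h .
\end{equation}

Divide the plane into lattice squares $S$ of side $h$, with centers $x_S$. Write $m_S=\int_SR=|m_S|\omega_S^2$ with $|\omega_S|=1$. To each $S$ attach finitely many amplitudes $c_i\in(0,\epsilon]$, all but at most one equal to $\epsilon$, such that
\begin{equation}\label{match}
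\sum_{i\in S}r^\kappa\Gamma(c_i)=|m_S| .
\end{equation}
Their number is at most $1+\delta h^2/(\epsilon r^\kappa)\le(h/2\varsigma)^2$. We can therefore place points $x_i$ in the concentric square of side $h/2$, so that all points, over all squares, are $\varsigma$-separated. All choices are made periodically. The \emph{atoms} are
\[
a_i(x)=c_i\,\omega_S^2\,r^{2-2\alpha}g\big(\bar\omega_S(x-x_i)/r\big),\qquad \mu_i:=\|a_i\|_{L^1(\R^2)}=c_ir^\kappa .
\]
Their supports are disjoint, and $\sum_{i\in S}\mu_i\le|m_S|\le\int_S|R|$.

\begin{Lemma}\label{atomcost}
Let $\mathfrak c_i$ be the cost of $a_i$ after a further zoom by $1/\lambda$. For suitable $\nu$ and $\cC_0$, independent of $\lambda$, and for large $\lambda$, we have $\mathfrak c_i\le\cC_0/2$ and $\sum_i\mathfrak c_i\le q\lambda^\kappa\cC$. The sum is over one period.
\end{Lemma}
\pf The zoomed atom has mass $\lambda^\kappa\mu_i=c_i\Theta^\kappa$ and meets at most $C\Theta^2$ unit squares. So
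\[
\mathfrak c_i\le\lambda^\kappa\mu_i+C\nu\Theta^2(\lambda^\kappa\mu_i)^\theta,
\]
which gives $\cC_0$. Choose $\nu$ so that $\mathfrak c_i\le(q_1/q_0)\lambda^\kappa\mu_i$ when $c_i=\epsilon$. By \eqref{match}, these atoms contribute at most $q_1\lambda^\kappa\|R\|_{L^1}$. The exceptional atom of $S$ costs at most $C(\Theta)(\lambda^\kappa|m_S|)^\theta$. All exceptional atoms together cost at most $C(\Theta)h^{-2}\nu^{-1}\lambda^{\theta\kappa}\cC$, which is below $(q-q_1)\lambda^\kappa\cC$ for large $\lambda$. \done

We now group the atoms periodically into $J$ batches. For (I) we use one batch. For (II) we fill the batches in turn, closing a batch as soon as the sum of its $\mathfrak c_i$ reaches $\cC_0/2$. Then each batch costs at most $\cC_0$, and $J\le2\lambda^\kappa+1$. Let $R_j$ be the sum of the atoms in batch $j$, and let $\tau_j=3j\lambda^{-2\alpha}$. By \eqref{param}, $\tau_J+2\lambda^{-2\alpha}\le h$. For an atom in batch $j$ put $t_i=\tau_j$ and $z_i=(t_i,x_i)$.

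\subsection{Estimates of velocity perturbations.}
On $[0,1)$, let $u+w$ be the piecewise solution that starts from $u(0-)$ and jumps by $\cD R_j$ at $\tau_j$. It exists by global regularity. Put $w=0$ outside $[0,1)$. On $[0,1)$ we have $w=\cD\Psi$, where
\begin{equation}\label{Psi}
\Psi(t)=-G_t*R+\sum_{t_i\le t}G_{t-t_i}*a_i-\int_0^tG_{t-s}*\big((2u+w)w\big)\,ds .
\end{equation}
For $i\in S$, the solution generated by $a_i$ alone is
\[
W_i(t,x)=\mathbf 1_{t\ge t_i}\,\omega_Sr^{1-2\alpha}W^{c_i}\big(r^{-2\alpha}(t-t_i),\bar\omega_S(x-x_i)/r\big).
\]
By Lemma \ref{seed},
\begin{equation}\label{Wi}
|W_i(z)|\le\frac{C\mu_i}{(r+\|z-z_i\|)^3},\qquad \iint|W_i|^2\le C\mu_i,\qquad \int a_i-\iint W_i^2=\omega_S^2r^\kappa\Gamma(c_i).
\end{equation}
On the strip $\Sigma=[0,1]\times\R^2$ define $\cK f(z)=\int_\Sigma k(z-y)f(y)\,dy$ and the majorants
\[
V_R(z)=\int k(z-(0,y))|R(y)|\,dy,\quad V_i(z)=\int k(z-(t_i,y))|a_i(y)|\,dy,\quad V=V_R+\sum_iV_i .
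\]
Then $|K_t*R|\le CV_R$ and $|W_i|\le CV_i$. Since $t_i\le h$ and $\sum_{i\in S}\mu_i\le\int_S|R|$,
\begin{equation}\label{late}
V(t,\cdot)\le C\varpi*|R|\le C\delta\qquad\text{for }\tfrac12\le t\le1 .
\end{equation}

\begin{Lemma}\label{pert}
Let $E=(2u+w)w-\sum_iW_i^2$. On $\Sigma$,
\[
\cK V\le C\epsilon,\qquad |w|\le CV,\qquad \cK|E|\le C\delta V,\qquad |u+w|\le\delta\lambda^{2\alpha-1}.
\]
\end{Lemma}
\pf Let $k_2(x)=\min\{|x|^{-\kappa},|x|^{-3}\}$, which is integrable on $\R^2$. Then $k_2*|R|\le C\delta$ and $k_2*|a_i|\le C\epsilon$. At most one $x_i$ lies at distance less than $\varsigma/2$ from a given $x$. By separation, the other atoms satisfy
\[
\sum_{|x_j-x|\ge\varsigma/2}k_2*|a_j|(x)\le C\epsilon r^\kappa\varsigma^{-2}\int k_2\le C\delta .
\]
Lemma \ref{conv} therefore gives
\begin{equation}\label{Kato}
\cK V_R\le C\delta,\qquad \cK V\le C\epsilon,\qquad \cK\Big(\sum_{i\ne j}V_iV_j\Big)\le C\delta V,\qquad \cK(fV)\le C\|\cK f\|_{L^\infty}V\quad(f\ge0).
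\end{equation}

For $t<1$ put $v=w+K_t*R-\sum_iW_i$, so that $v=-\cS E$. Suppose that $|v|\le\phi V$ up to a time $t'$, where $\phi\le1$. Up to that time,
\[
|E|\le C\Big(\delta V+V_RV+\phi V^2+\sum_{i\ne j}V_iV_j\Big).
\]
By \eqref{Kato},
\begin{equation}\label{boot}
\cK(\mathbf 1_{t\le t'}|E|)\le C(\delta+\epsilon\phi)V .
\end{equation}
The function $E$ is bounded, and $\inf_\Sigma V>0$ by periodicity. Hence, for $t\ge t'$,
\[
|v|\le C(\delta+\epsilon)V+C\|E\|_{L^\infty}(t-t')^{1/2},
\]
and the bound $|v|\le V$ persists for an additional time independent of $t'$. Starting from $t'=0$, it holds on $[0,1)$. By \eqref{boot}, the best $\phi$ satisfies $\phi\le C\delta+C\epsilon\phi$, so $\phi\le C\delta$. This proves the second and third estimates.

Finally, apply $\cD$ to \eqref{Psi}. Since $|\cD R|\le2$ and the $x_i$ are $r$-separated,
\[
\|w\|_{L^\infty}\le C+C\sup_x\sum_i\frac{\mu_i}{(r+|x-x_i|)^3}+C\epsilon\|w\|_{L^\infty}\le Cr^{1-2\alpha}+C\epsilon\|w\|_{L^\infty}.
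\]
Thus $|u+w|\le C\Theta^{1-2\alpha}\lambda^{2\alpha-1}\le\delta\lambda^{2\alpha-1}$. \done

\section{Reynolds stress}\label{S4}
The field $u+w$ is continuous at $t=0$. Besides the jumps at the times $\tau_j$, it has a jump at $t=1$ with stress $R'=-\Psi(1-)$.

\subsection{The residual stress.}
\begin{Lemma}\label{resid}
$|R'|\le C\delta\,\varpi*|R|$.
\end{Lemma}
\pf By \eqref{Psi},
\[
R'=\sum_S\Big[G_1*(\mathbf 1_SR)-\sum_{i\in S}\Big(G_{1-t_i}*a_i-\int_0^1G_{1-t}*W_i^2\,dt\Big)\Big]+\int_0^1G_{1-t}*E\,dt .
\]
Since $|G|\le Ck$ for times at most $1$, the last term is bounded by $C\delta\,\varpi*|R|$, by Lemma \ref{pert} and \eqref{late}.

In the bracket, replace each kernel $G_{1-t}(x-y)$ by $G_1(x-x_S)$, and extend the integral of $W_i^2$ to all times. The result is zero by \eqref{match} and \eqref{Wi}. It remains to bound the error made.

If $0\le t\le2h$ and $|y-x_S|\le2h$, the two kernels differ by at most $Ch\,\varpi(x-x_S)$. This covers $\mathbf 1_SR$, the atoms, and the part of $W_i^2$ where $\|z-z_i\|\le h$. The resulting error is at most $Ch\,\varpi(x-x_S)\int_S|R|$.

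Where $\|z-z_i\|>h$, we have $|W_i|^2\le C\mu_i^2h^{-3}k(z-z_i)$, and the integral of $|W_i|^2$ over this region is at most $C\mu_i^2h^{-\kappa}$. By Lemma \ref{conv} and \eqref{param}, the region contributes at most
\[
C\mu_i^2h^{-3}\varpi(x-x_S)\le C\delta\mu_i\varpi(x-x_S),
\]
both before and after the replacement. Summing over $i$ and $S$ proves the lemma. \done

\subsection{Inductive estimates.}
We complete the proof of Proposition \ref{iter}. The first bound in \eqref{costs} follows from Lemma \ref{atomcost}. By Lemma \ref{resid}, for unit squares with centers $x_Q$,
\[
\|R'\|_{L^1(Q)}\le C\delta\sum_{Q'}\varpi(x_Q-x_{Q'})\|R\|_{L^1(Q')} .
\]
Since $3\theta\ge\frac94>2$, the function $\varpi^\theta$ is summable over $\mathbb Z^2$. A zoom by $\frac12$ changes the cost by a bounded factor. Hence $\cC'\le C\delta^{3/4}\cC$.

By \eqref{Psi} and Lemma \ref{pert}, with integrals over one period,
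\[
\|\Psi(t)\|_{L^1}\le C\|R\|_{L^1}+C\iint(V+V^2)\le C(1+\|\cK V\|_{L^\infty})\|R\|_{L^1}.
\]
This is the first bound in \eqref{sizes}.

The intervals $[\tau_j,\tau_j+2\lambda^{-2\alpha}]$ and $[1,1+2^{1-2\alpha}]$ are disjoint and lie in $(0,2]$. Zoom the jump at $\tau_j$ by $1/\lambda$. Its stress is then bounded by $C\Theta^{2-2\alpha}\le\delta$, and the velocity is bounded by $\delta$ for times in $[-3,2]$. Lemma \ref{reg} bounds all derivatives of the left limit. The jump is a sum of separated copies of $\cD g$, whose derivatives are $O(\varpi)$. So its derivatives are also bounded in terms of $\alpha$ alone.

At $t=1$ we have $|R'|\le C\delta^2\le\delta$. By \eqref{late}, $|u|+|u+w|\le C\delta\le1$ on $[\frac12,1)$, and Lemma \ref{reg} bounds the derivatives of both one-sided limits. These bounds define $M_j^*$, and all new jumps are well-prepared.

Finally, apply Lemma \ref{reg} to $u$, and to $u+w$ between consecutive jumps. This gives the second bound in \eqref{sizes}. \done

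\section{The whole super-critical regime}\label{S5}
In this section $1\le\alpha<2$ unless stated otherwise, and $Q_0=[-\frac12,\frac12)^2$.

\subsection{Localization of self-similar flows.}
Let $u_*$ be continuous on $(0,\infty)\times\R^2$. Assume that, for some distribution $u_{*0}$ and some $\Lambda>1$,
\begin{equation}\label{dss}
u_*=e^{-tA}u_{*0}-\cS(u_*^2),\qquad |u_*(z)|\le C\|z\|^{1-2\alpha},\qquad u_*(t,x)=\Lambda^{2\alpha-1}u_*(\Lambda^{2\alpha}t,\Lambda x).
\end{equation}
Consider mild solutions of the linearized equation
\begin{equation}\label{lin}
\partial_tw+Aw+2\cD(u_*w)=0 .
\end{equation}
Its period map is $\cM:w(1,\cdot)\mapsto w(\Lambda^{2\alpha},\Lambda\,\cdot)$, acting on bounded continuous fields on $\R^2$. Spectral statements refer to the complexification. The next lemma is a variant of the localizations in \cite{JS,ABC2,HWY}.

\begin{Lemma}\label{local}
Let $u_0$ be a periodic divergence-free distribution such that $v_0:=e^{-tA}(u_0-u_{*0})$ satisfies $|v_0(z)|\le C\|z\|$ on $(0,1]\times Q_0$. Then \eqref{NS} has a weak solution $u$, smooth for $t>0$, with $u-u_*$ bounded on $(0,T]\times Q_0$. If $\cM$ has spectral radius larger than $1$, there is a continuum of such solutions.
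\end{Lemma}
\pf {\bf Step 1: the linear problem.} Write $\cM=\cM_0+\cM_1$, where $\cM_0$ is the period map for $u_*=0$. All powers of $\cM_0$ have norm at most $\|G_1\|_{L^1}$. The Duhamel term $\cM_1$ maps the unit ball to a set of uniformly H\"older functions that tend to zero uniformly at infinity, so it is compact. Hence the spectrum of $\cM$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Fix $0<b<\min\{1,\kappa\}/(2\alpha)$ such that the circle of radius $\Lambda^{2\alpha b}$ misses the spectrum. If the spectral radius exceeds $1$, we also take $\Lambda^{2\alpha b}$ below it. Let $\Pi$ be the spectral projection for the exterior of this circle. For a small $t_0$, write $[f]_e=\sup_{0<t\le t_0}t^{-e}\|f(t)\|_{L^\infty}$, and put $b'=b-1+\frac1{2\alpha}$.

We claim that $w=-\cS(2u_*w+F)$ has a solution $w=\mathcal GF$, linear in $F$, with
\[
[\mathcal GF]_b\le C_1[F]_{b'}
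\]
and $C_1$ independent of $t_0$. Extend $F$ by zero after $t_0$, and put $X_j=w(\Lambda^{2\alpha j},\Lambda^j\,\cdot)$. By scaling, the equation between consecutive times becomes $X_{j+1}=\cM X_j+f_j$, with $\|f_j\|_{L^\infty}\le C\Lambda^{2\alpha bj}[F]_{b'}$. It is solved by
\[
X_j=\sum_{i<j}\cM^{j-1-i}(1-\Pi)f_i-\sum_{i\ge j}\cM^{j-1-i}\Pi f_i ,
\]
which obeys the same bound. Since $X_j\to0$ as $j\to-\infty$, the integral equation holds from time $0$. This proves the claim.

If the spectral radius exceeds $1$, take an eigenvector $X$ with $\re X\ne0$ and eigenvalue $\mu$ of largest modulus. Then $X_j=\re(\mu^jX)$ defines a solution of $w_u=-\cS(2u_*w_u)$. It does not vanish identically on any interval $(0,t_0)$, and $[w_u]_b\to0$ as $t_0\to0$. Otherwise put $w_u=0$.

{\bf Step 2: the nonlinear problem.} Given $w$ on $\R^2$ and $v$ on $Q_0$, let $u$ be the periodic extension of $(u_*+v_0+w+v)|_{Q_0}$. For $|c|\le1$ consider the system
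\begin{equation}\label{fix}
w=cw_u+\mathcal GF,\qquad v=-\cS(\mathbf 1_{Q_0^c}u^2)\big|_{Q_0},
\end{equation}
where
\[
F=\mathbf 1_{Q_0}\big(2u_*(v_0+v)+(v_0+w+v)^2\big)-\mathbf 1_{Q_0^c}\big(2u_*w+u_*^2\big).
\]
We work on the set $[w]_b,[v]_b\le1$, and $o(1)$ refers to $t_0\to0$. Since $|u_*v_0|\le Ct^{1/\alpha-1}$ on $Q_0$, we have $[F]_{b'}\le C_2[v]_b+o(1)$. The part of $F$ other than $2\mathbf 1_{Q_0}u_*v$ has Lipschitz constant $o(1)$. For periodic $f$ and $x\in Q_0$, Lemma \ref{kernel} gives
\[
|\cS(\mathbf 1_{Q_0^c}f)(t,x)|\le C\int_0^t\Big((t-s)^{-\frac1{2\alpha}}\|f(s)\|_{L^\infty(Q_0\setminus B_{1/4})}+\|f(s)\|_{L^1(Q_0)}\Big)ds .
\]
Also, for $t\le1$,
\begin{equation}\label{mass}
\int_0^t\!\!\int_{Q_0}\|z\|^{2-4\alpha}dz\le Ct^{\kappa/2\alpha}\log(2/t).
\end{equation}
So the right side of the equation for $v$ has norm and Lipschitz constant $o(1)$. For small $t_0$, \eqref{fix} is therefore a contraction on the unit ball of the norm $[w]_b+(1+2C_1C_2)[v]_b$.

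The fixed point satisfies $w=-\cS(\mathbf 1_{Q_0}u^2-u_*^2)$. Adding the equations for $u_*$, $v_0$, $w$ and $v$ gives $u=e^{-tA}u_0-\cS(u^2)$ on $Q_0$, hence everywhere by periodicity. By \eqref{mass}, $u\in L^2_{t,x}$. It is smooth for $t>0$ by Lemma \ref{reg}, and it extends to $[0,T]$. Finally, $u$ determines $w$ and $v$, and hence $cw_u$. So different $c$ give different solutions when $w_u\ne0$. \done

\begin{Lemma}\label{allspaces}
If moreover $u_0\in B^{2/p+1-2\alpha}_{p,\infty}$ for all $p\in[1,\infty]$, then these solutions belong to $\mathbb X$.
\end{Lemma}
\pf The condition $\sigma>0$ is open, so we may assume $p>1$. Let $t$ be small and $\ell=t^{1/2\alpha}$. We have $u-e^{-tA}u_0=\cD\Psi$ with $\Psi=-\int_0^tG_{t-t'}*u^2\,dt'$. By \eqref{mass}, $\|\Psi(t)\|_{L^1}\le C\ell^\kappa\log(2/t)$. Lemma \ref{reg}, rescaled to $[t/2,t]$, gives $|\nabla^ju(t)|\le C_j\ell^{1-2\alpha-j}$. The same bound holds for $e^{-tA}u_0$. Lemma \ref{interp} and the assumption on $u_0$ now give
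\[
\|u(t)\|_{W^{s,p}}\le C+C\log(2/t)\,t^{\frac\sigma{2\alpha}-\frac1\gamma},
\]
which belongs to $L^\gamma_t$. \done

\subsection{An unstable circular flow.}\label{vortex}
In this subsection, complex numbers denote complexified scalars rather than vectors.

By Bochner's relation, $e^{-tA}$ acts on fields $f(|x|)x^\perp$ as the same semigroup on $\R^4$ acts on the radial function $f$. This extends by approximation to $f=|x|^{-2\alpha+in}$, which is locally integrable on $\R^4$. Let $\Omega_n(r)$ be the evolution of this $f$ on $\R^4$ at time $n^{-2\alpha}$. It is smooth, and $|\Omega_n^{(j)}(r)|\le C_{n,j}(1+r)^{-2\alpha-j}$ by Lemma \ref{kernel}. Put
\begin{equation}\label{ustar}
\begin{gathered}
u_{*0}=\mathsf M|x|^{-2\alpha}\cos(n\log|x|)\,x^\perp,\\
u_*=e^{-tA}u_{*0}=\mathsf M\re\big[\varrho^{-2\alpha+in}\Omega_n(|x|/\varrho)\big]x^\perp,\qquad \varrho=nt^{1/2\alpha}.
\end{gathered}
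\end{equation}
The nonlinear term of a circular flow is a gradient, so $\cS(u_*^2)=0$. Thus \eqref{dss} holds with $\Lambda=e^{2\pi/n}$, for every $\mathsf M$.

\begin{Lemma}\label{envelope}
Let $a(r)=r^{-2\alpha}\exp(-r^{-2\alpha})$. Then $\sup_{r>0}|\Omega_n(r)-a(r)r^{in}|\to0$ as $n\to\infty$.
\end{Lemma}
\pf Here $G$ denotes the kernel on $\R^4$ at time $1$, so $\Omega_n=n^4G(n\,\cdot)*|y|^{-2\alpha+in}$. Split $|y|^{-2\alpha+in}$ with a smooth cut-off equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$.

In the inner part, integrate by parts four times with $y\cdot\nabla$. This bounds it by
\[
C\int_{|y|\le2\rho}(n^{-4}+|y|^4)\,|y|^{-2\alpha}\,n^4(1+n|x-y|)^{-5}dy\le C(n^{-\kappa}+\rho^\kappa).
\]
The outer part is $\int G(y)f_\rho(x-y/n)|x-y/n|^{in}dy$. Here $f_\rho$ is bounded and Lipschitz, vanishes on $B_\rho$, and equals $|x|^{-2\alpha}$ outside $B_{2\rho}$. Uniformly for bounded $y$ and $|x|\ge\rho/2$,
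\[
n\log|x-y/n|=n\log|x|-x\cdot y/|x|^2+o(1).
\]
So the outer part equals $f_\rho(x)|x|^{in}\exp(-|x|^{-2\alpha})+o(1)$, uniformly in $x$. Let $n\to\infty$ and then $\rho\to0$. \done

Fix an integer $m\ge2$, and let $H=L^2((0,\infty),r\,dr)$. A vorticity of angular mode $m$ with profile $\zeta\in H$ has a stream function with profile
\[
\psi(r)=-\frac1{2m}\int_0^\infty\min\{r/\rho,\rho/r\}^m\zeta(\rho)\,\rho\,d\rho,\qquad |\psi|/r+|\psi'|\le C\|\zeta\|_H .
\]
On this mode, the Euler equations linearized at $\Omega(|x|)x^\perp$ have the generator
\[
L[\Omega]\zeta=-im\Omega\zeta+im\,(r\Omega''+3\Omega')\,\psi/r .
\]
For real bounded $\Omega$, the first term is bounded and skew-adjoint. The second has Hilbert-Schmidt norm at most $C\|r\Omega''+3\Omega'\|_H$. Put $L_\phi=L[\re(e^{i\phi}\Omega_n)]$ for $\phi\in\R/2\pi\mathbb Z$. Its spectrum off the imaginary axis consists of isolated eigenvalues of finite multiplicity.

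\begin{Lemma}\label{gap}
There are $m$, $n$ and $\mu_0>0$ such that, for every $\phi$, the operator $L_\phi$ has no spectrum on the line $\re\mu=\mu_0$ and has an eigenvalue with $\re\mu>\mu_0$.
\end{Lemma}
\pf {\bf Step 1: Rayleigh's equation.} Let $\Omega=\re(e^{i\phi}\Omega_n)$, and write an eigenvalue as $-imc$ with $\im c>0$. The eigenvalue equation is
\[
(\Omega-c)\big(\psi''+\psi'/r-m^2\psi/r^2\big)=(r\Omega''+3\Omega')\psi/r .
\]
We use the classical substitution $\psi=r(\Omega-c)f$ (compare \cite{Howard}), which removes the derivatives of $\Omega$. With $y=\log r$ and $P=(\Omega-c)^2$, it gives
\begin{equation}\label{Ray}
(e^{2y}Pf_y)_y=(m^2-1)e^{2y}Pf .
\end{equation}
Equivalently, $Y=e^y(f,Pf_y)$ solves
\[
Y_y=BY,\qquad B=\begin{pmatrix}1&P^{-1}\\(m^2-1)P&-1\end{pmatrix}.
\]
The matrix $B$ has eigenvalues $\pm m$ and has limits as $y\to\pm\infty$. So a solution that is $O(e^{3|y|/2})$ at an end is $O(e^{-3|y|/2})$ there. We call it \emph{decaying} at that end. An eigenfunction gives $Y=O(e^y)$, which therefore decays at both ends. Conversely, a nonzero solution decaying at both ends gives the eigenfunction $\zeta=(r\Omega''+3\Omega')f\in H$.

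For such a solution, $\int e^{2y}P\,(|f_y|^2+(m^2-1)|f|^2)\,dy=0$. Since $\max a=1/e$, we have $|\Omega|\le\frac12$ for large $n$. Then $\re(P/c^2)>0$ if $|c|>1$. So all eigenvalues have $|c|\le1$.

{\bf Step 2: the limit $n\to\infty$.} Let $c\in\mathcal U=\{|c|<2,\ \im c>\frac1{10}\}$. By Lemma \ref{envelope}, along any sequence of phases, $B$ converges weakly-$*$ in $L^\infty(\R)$ to a matrix $B_\infty$. In $B_\infty$, the entries $P^{\pm1}$ are replaced by
\[
\frac1{2\pi}\int_0^{2\pi}(a\cos\vartheta-c)^{\pm2}d\vartheta,\qquad a=a(e^y).
\]
In particular $B_\infty$ does not depend on the phases.

Let $B_0$ be the matrix for $\Omega=0$. It has eigenvectors $e_\pm=(1,(\pm m-1)c^2)$, and $\partial_y-B_0$ has a Green function $\Gamma_0(y)=O(e^{-m|y|})$. Fix a large $y_0$. Then $B-B_0$ and $B_\infty-B_0$ are uniformly small for $|y|\ge y_0$, $c\in\mathcal U$ and large $n$. On the half-lines $\pm y\ge y_0$, the equations
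\[
Y^\pm=e^{\mp my}e_\mp+\Gamma_0*\big(\mathbf 1_{\pm y\ge y_0}(B-B_0)Y^\pm\big)
\]
are contractions in the norm $\sup e^{3|y|/2}|Y|$. Their solutions are holomorphic in $c$, and each spans the solutions decaying at its end. Continue them to $\R$ and put $\mathcal E_{n,\phi}(c)=\det(Y^-(0),Y^+(0))$. Define $\mathcal E_\infty$ from $B_\infty$ in the same way. The zeros of $\mathcal E_{n,\phi}$ correspond exactly to the eigenvalues with $c\in\mathcal U$.

The functions $Y^\pm$ are locally uniformly Lipschitz and decay uniformly. So we can pass to the limit in the integral equations, and uniqueness identifies the limit. By Vitali's theorem, $\mathcal E_{n,\phi}\to\mathcal E_\infty$ locally uniformly in $\mathcal U$, uniformly in $\phi$.

{\bf Step 3: a zero of $\mathcal E_\infty$.} For $c=i\tau$, the two averages are $\frac12a^2-\tau^2$ and $-\tau(a^2+\tau^2)^{-3/2}$. The limit system becomes
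\begin{equation}\label{SL}
-(e^{2y}\pi_\tau f_y)_y+(m^2-1)e^{2y}\big(\tau^2-\tfrac12a^2\big)f=0,\qquad \pi_\tau=\tau^{-1}(a^2+\tau^2)^{3/2}.
\end{equation}
Consider
\[
N(\tau)=\sup_{0\ne e^yf\in H^1(\R)}\ \frac{\frac12\int e^{2y}a^2f^2\,dy}{\int e^{2y}\big((m^2-1)^{-1}\pi_\tau f_y^2+\tau^2f^2\big)dy}.
\]
The supremum is attained because $a\to0$ at both ends, and it is continuous in $\tau$. Clearly $N(1)<1$, and so $\mathcal E_\infty(i)\ne0$. Near $y=0$ we have $\frac12a^2>\frac1{25}$. Testing with a fixed function supported there, we can fix $m$ so large that $N(\frac15)>1$. Then $N(\tau_*)=1$ for some $\tau_*\in(\frac15,1)$. The maximizer solves \eqref{SL} and has $Y\in H^1(\R)$. Thus $\mathcal E_\infty(i\tau_*)=0$.

The zeros of $\mathcal E_\infty$ are isolated. Choose $\tau_0\in(\frac1{10},\frac15)$ such that none of them has imaginary part $\tau_0$. By Step 2, the bound $|c|\le1$ and Hurwitz's theorem, the lemma holds with $\mu_0=m\tau_0$ for large $n$. \done

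\begin{Lemma}\label{unstable}
For this $n$ and all large $\mathsf M$, the period map of \eqref{ustar} has spectral radius larger than $1$.
\end{Lemma}
\pf Let $\Pi_\phi\ne0$ be the spectral projection of $L_\phi$ for $\re\mu>\mu_0$. The operators $L_\phi$ are bounded and norm-continuous in $\phi$. So $\Pi_\phi$ is norm-continuous, and there are $0<\mu_1<\mu_2$ such that, for all $\phi$ and $s\ge0$,
\begin{equation}\label{dich}
\|e^{sL_\phi}(1-\Pi_\phi)\|\le Ce^{\mu_1s},\qquad \|e^{-sL_\phi}\Pi_\phi\|\le Ce^{-\mu_2s}.
\end{equation}
Fix a large $s_0$, and put
\[
t_j=(1+n^{2\alpha}s_0/\mathsf M)^j,\qquad \varrho_j=nt_j^{1/2\alpha},\qquad \phi_j=n\log\varrho_j .
\]
On $[t_j,t_{j+1}]$ use the variables $x/\varrho_j$ and $s=\mathsf M\varrho_j^{-2\alpha}(t-t_j)\in[0,s_0]$. On mode $m$, the curl of \eqref{lin} becomes
\[
\partial_s\zeta+\mathsf M^{-1}A\zeta=(L_{\phi_j}+o(1))\zeta .
\]
Here $o(1)$ tends to zero in operator norm as $\mathsf M\to\infty$, uniformly in $j$ and $s$. Let $T_j$ be the propagator over $[0,s_0]$, followed by the unitary dilation of $H$ that passes to the variable $x/\varrho_{j+1}$. We claim that, for large $\mathsf M$ and all $j$,
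\begin{equation}\label{three}
\|T_j-e^{s_0L_{\phi_j}}\|\le3 .
\end{equation}

It suffices to consider sequences with $\mathsf M\to\infty$ and $\phi_j\to\phi$. We may replace $L_{\phi_j}+o(1)$ by $L_\phi$, at a cost $o(1)$ in norm. Write $L_\phi=L'+L''$, with $L'$ skew-adjoint and $L''$ compact. The contractions $e^{s(L'-A/\mathsf M)}$ converge strongly to $e^{sL'}$, and so do their adjoints to $e^{-sL'}$. The dilations converge strongly to the identity. Expand both operators in \eqref{three} in Dyson series in $L''$. By compactness of $L''$, the terms containing it converge in norm, and the series converge uniformly. The two remaining terms each have norm at most $1$. This proves \eqref{three}.

Let $\mathfrak C_j=\{\zeta:\|(1-\Pi_{\phi_j})\zeta\|\le\|\Pi_{\phi_j}\zeta\|\}$. For $\zeta\in\mathfrak C_j$ put $\zeta'=e^{s_0L_{\phi_j}}\Pi_{\phi_j}\zeta$. By \eqref{dich} and \eqref{three},
\[
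\|\zeta'\|\ge C^{-1}e^{\mu_2s_0}\|\Pi_{\phi_j}\zeta\|,\qquad \|T_j\zeta-\zeta'\|\le Ce^{(\mu_1-\mu_2)s_0}\|\zeta'\| .
\]
Also $\|\Pi_{\phi_{j+1}}-\Pi_{\phi_j}\|\to0$ uniformly as $\mathsf M\to\infty$. Taking first $s_0$ and then $\mathsf M$ large, we obtain
\[
T_j\zeta\in\mathfrak C_{j+1},\qquad \|\Pi_{\phi_{j+1}}T_j\zeta\|\ge2\|\Pi_{\phi_j}\zeta\|,\qquad t_j\le(3/2)^j .
\]
The cone $\mathfrak C_0$ has interior, so it contains a nonzero element of $C_c^\infty(0,\infty)$. The corresponding velocity lies in every $H^N(\R^2)$. The solution $w$ of \eqref{lin} with this value at $t=1$ satisfies $\|\operatorname{curl}w(t_j)\|_{L^2}\ge c\,2^j$ with $c>0$.

If $\cM$ had spectral radius at most $1$, then $\|w(t)\|_{L^\infty}\le Ct$ for $t\ge1$. Since $\|\nabla^2u_*(t)\|_{L^2}\le C/t$, the vorticity equation would give
\[
\frac d{dt}\|\operatorname{curl}w\|_{L^2}\le C\|w\|_{L^\infty}\|\nabla^2u_*\|_{L^2}\le C .
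\]
Then $c\,2^j\le Ct_j\le C(3/2)^j$ for all $j$, which is impossible. \done

\subsection{A self-similar flow with zero datum.}
\begin{Lemma}\label{zero}
There is $\alpha_0<2$ such that, for $\alpha_0<\alpha<2$, there is a continuous $U\ne0$ with $|U|\le C\varpi$ for which $u_*=t^{\frac1{2\alpha}-1}U(t^{-\frac1{2\alpha}}x)$ satisfies \eqref{dss} with $u_{*0}=0$.
\end{Lemma}
\pf Let $\alpha\in[\frac32,2]$ and $\kappa'=\kappa/2\alpha$. Constants in this proof are uniform in $\alpha$.

{\bf Step 1: reduction to one equation.} Let $X$ be the real Banach space of continuous $U:\R^2\to\mathbb C$ with $U(\bar x)=\overline{U(x)}$ and finite norm $\sup|U|/\varpi$. It contains $U_1:=\cD G_1$. For a product $F$ of two elements of $X$, the integral $\int F$ is real. Put $F_s(x)=s^{-1/\alpha}F(s^{-1/2\alpha}x)$ and
\[
\mathcal B(F)=\int_0^1s^{\kappa'-1}\Big(K_{1-s}*F_s-U_1\int F\Big)ds .
\]
For $s\le\frac12$, Lemma \ref{kernel} gives
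\[
|K_{1-s}(x-s^{1/2\alpha}y)-K_1(x)|\le Cs^{1/4}(1+|y|)^3\varpi(x).
\]
For $s\ge\frac12$ it gives $|K_{1-s}|*\varpi^2\le C(1-s)^{-1/3}\varpi$. Hence $\|\mathcal B(UU')\|_X\le C\|U\|_X\|U'\|_X$.

Since $u_*^2(s)=s^{\kappa'-1}(U^2)_s$, for $\alpha<2$ the equation $u_*=-\cS(u_*^2)$ follows from
\begin{equation}\label{LS}
U=aU_1-\mathcal B(U^2),\qquad \kappa'a=-\int U^2 .
\end{equation}
For small $a>0$, the first equation has a solution $U=aU_1-a^2\mathcal B(U_1^2)+O(a^3)$ in $X$, continuous in $a$. By \eqref{sym}, $U_1^2(ix)=-U_1^2(x)$, so $\int U_1^2=0$. The second equation becomes
\[
\kappa'=2c_\alpha a^2+O(a^3),\qquad c_\alpha:=\int U_1\,\mathcal B(U_1^2).
\]
If $\liminf_{\alpha\uparrow2}c_\alpha>0$, the intermediate value theorem gives a solution $a>0$ for all $\alpha<2$ close to $2$. Then $U\neq0$, and $|u_*|\le Ct^{\kappa'}\|z\|^{-3}\le C\|z\|^{1-2\alpha}$.

{\bf Step 2: the sign of $c_\alpha$.} The Fourier transform of $\operatorname{curl}U_1$ is $\xi_1\xi_2e^{-|\xi|^{2\alpha}}$. Let $\mathcal N=\operatorname{curl}\cD(U_1^2)=U_1\cdot\nabla\operatorname{curl}U_1$. With $\zeta=\xi-\eta$ and $E=e^{-|\eta|^{2\alpha}-|\zeta|^{2\alpha}}$, the Biot-Savart law and symmetrization give
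\[
\hat{\mathcal N}(\xi)=\frac1{8\pi^2}\int\im(\bar\eta\zeta)\,\frac{|\zeta|^2-|\eta|^2}{|\eta\zeta|^2}\;\frac{\re(\bar\eta^2\zeta^2)-\re(\eta^2\zeta^2)}8\;E\,d\eta .
\]
Write $\xi=2\rho e^{i\varphi}$, $\eta=e^{i\varphi}(\rho+z)$ and $\zeta=e^{i\varphi}(\rho-z)$, with $z\in\mathbb C$. Put $v=v_1+iv_2=\rho^2-z^2$. Then
\[
\im(\bar\eta\zeta)\,(|\zeta|^2-|\eta|^2)=-4\rho^2v_2,\qquad \eta\zeta=e^{2i\varphi}v .
\]
Terms odd under $z\mapsto\bar z$ integrate to zero. The map $z\mapsto v$ is two-to-one with Jacobian $4|\rho^2-v|$. We obtain
\[
\hat{\mathcal N}(\xi)=-\mathfrak n(|\xi|)\sin4\varphi,\qquad \mathfrak n(2\rho)=\frac{\rho^2}{16\pi^2}\int\frac{v_1v_2^2}{|v|^2}\,\frac E{|\rho^2-v|}\,dv .
\]

Now $|\eta||\zeta|=|v|$ and $|\eta|^2+|\zeta|^2=2\rho^2+2|\rho^2-v|$. At fixed $|v|$, the sum $|\eta|^{2\alpha}+|\zeta|^{2\alpha}$ therefore increases with $|\rho^2-v|$. So, for $v_1>0$, the weight $E/|\rho^2-v|$ is strictly larger at $(v_1,v_2)$ than at $(-v_1,v_2)$. Pairing these points writes $\mathfrak n$ as the integral of a positive function.

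For divergence-free fields $U,U'$, Plancherel's theorem gives
\[
\re\int UU'=-\frac1{4\pi^2}\int\frac{\cos2\varphi}{|\xi|^2}\,\widehat{\operatorname{curl}U}\;\overline{\widehat{\operatorname{curl}U'}}\,d\xi .
\]
The curl of $K_{1-s}*(U_1^2)_s$ has Fourier transform $s^{-1/\alpha}e^{-(1-s)|\xi|^{2\alpha}}\hat{\mathcal N}(s^{1/2\alpha}\xi)$. Hence
\[
c_\alpha=\frac1{16\pi^2}\int_0^1\!\!\int s^{\kappa'-1-\frac1\alpha}\,e^{-(2-s)|\xi|^{2\alpha}}\,\mathfrak n(s^{\frac1{2\alpha}}|\xi|)\,\sin^24\varphi\,d\xi\,ds>0 .
\]
After the pairing, all integrands are nonnegative and continuous in $\alpha$. Fatou's lemma gives $\liminf_{\alpha\uparrow2}c_\alpha\ge c_2>0$. \done

\section{Proof of main results}\label{S6}

\noindent{\bf Proof of Theorem \ref{main}.}
{\bf Step 1: parameters.} We use alternative (I) of Proposition \ref{iter} if $\gamma\le p$, and (II) if $\gamma>p$. In case (I), $\gamma<\infty$ because $\sigma>0$. Let $\vartheta=2$ in case (II), and let $\vartheta\in(0,2]$ be small in case (I). Take $\theta$ so close to $1$ that
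\[
\iota:=(1-\theta)(2\alpha-2+\vartheta)<2\alpha-2 .
\]
If \eqref{new} is strict, we also require $\sigma-\kappa/p>\vartheta+\iota$ in case (I), and $\sigma-\kappa/\gamma>\iota$ in case (II).

Next choose $\delta$, and then $\lambda$, such that $q+C_*\delta^{3/4}<1$ and $3\lambda^{-2\alpha\eta}+2^{-2\alpha\eta}<1$. In case (I) we also require
\begin{equation}\label{Xi}
\Xi(s,p):=(q\lambda^\kappa)^{\gamma/p}\lambda^{-\gamma\sigma}+(C_*\delta^{3/4})^{\gamma/p}2^{-\gamma\sigma}<1 .
\end{equation}
For $p<\infty$ this holds for small $\delta$, since $\sigma\ge\kappa/p$. For $p=\infty$ it holds for large $\lambda$. Finally fix $D\in(0,\kappa)$ with $\lambda^{\kappa-D}(q+C_*\delta^{3/4})\le1$. None of these choices depends on $\tilde u$ or $\varepsilon_*$.

{\bf Step 2: the iteration.} Let $\ell\in2^{-\mathbb N}$ be small, and let $M_j=M_j^*+1+\|\tilde u\|_{C_tC^j_x}$. Divide $[0,T]$ into $\lceil\ell^{-\vartheta}\rceil$ equal intervals. On each, let $u^{(0)}$ be the smooth solution that agrees with $\tilde u$ at the left endpoint. Then $\|u^{(0)}-\tilde u\|_{L^\infty_tC^j_x}\le C_j\ell^\vartheta$. Enlarge $M_j$ by this $C_j$, which does not depend on $\ell$.

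Each jump $v$ is mean-free and divergence-free. So $v=\cD R$ with $R=2\Delta^{-1}(\nabla v+\nabla v^T)$, and $|R^\ell|\le C\ell^{2\alpha-2+\vartheta}$. For small $\ell$, these jumps are well-prepared at scale $\ell$, with cost at most $C\ell^{\vartheta-\kappa-\iota}$. In case (II) this is at most $\cC_0$.

Obtain $u^{(n+1)}$ by applying Proposition \ref{iter} to every jump of $u^{(n)}$. Let $\ell_i$, $I_i$, $\cC_i$ be the scales, intervals and costs of the jumps of $u^{(n)}$. The intervals are disjoint. By \eqref{costs} and the choice of $D$,
\begin{equation}\label{sum}
\ell_i\le2^{-n}\ell,\qquad \sum_i\ell_i^D\cC_i\le C\ell^{D-\kappa-\iota}.
\end{equation}
Let $p'>1$, $s'>-1/p'$, $\gamma'\in[1,\infty]$ and $\sigma'=\sigma(s',\gamma',p')$. By \eqref{sizes} and Lemma \ref{interp},
\begin{equation}\label{Zn}
\|u^{(n+1)}-u^{(n)}\|_{L^{\gamma'}_tB^{s'}_{p',1}}\le CZ_n,\qquad Z_n:=\Big(\sum_i\big(\cC_i^{1/p'}\ell_i^{\sigma'}\big)^{\gamma'}\Big)^{1/\gamma'},
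\end{equation}
with a supremum if $\gamma'=\infty$.

{\bf Step 3: convergence.} Take $\gamma'=p'=2$ and $0\le2s'<\kappa-D$. Then \eqref{sum} gives
\[
Z_n^2\le C2^{-n(\kappa-D-2s')}\ell^{-\iota-2s'} .
\]
So $u^{(n)}$ converges in $L^2_tH^{s'}_x$ to a field $u$, and $\|u-u^{(0)}\|_{L^2_{t,x}}\le C\ell^{-\iota/2}$. The total stress in \eqref{NSR} is at most $\sum_i\ell_i^\kappa\cC_i$, which tends to zero. This proves $(i)$.

By the equation, $\|\partial_t\hat u(\cdot,\xi)\|_{L^1_t}\le C|\xi|^4$, so $u\in H^{1/4}_tH^{-6}_x$. Interpolation with $L^2_tH^{s'}_x$, $s'>0$, gives $u\in H^\beta_{t,x}$ for small $\beta$.

Now take $\gamma'=\gamma$, and take $(s',p')$ close to $(s,p)$ with $s'>s$, $p'\ge p$ and $p'>1$. In case (I), $\Xi(s',p')<1$ by continuity, and \eqref{costs} gives
\[
Z_n\le\Xi(s',p')^{n/\gamma}Z_0,\qquad Z_0\le C\ell^{\sigma'-\kappa/p'-\vartheta-\iota}.
\]
In case (II), we have $\cC_i\le\cC_0$, $p'\le\gamma$ and $\sigma'>D/\gamma$. So \eqref{sum} gives
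\[
Z_n\le C2^{-n(\sigma'-D/\gamma)}\ell^{\sigma'-(\kappa+\iota)/\gamma}.
\]
In both cases $\sum_nZ_n<\infty$, so $u\in L^\gamma_tW^{s',p}_x$. If \eqref{new} is strict, the sum tends to zero with $\ell$. Moreover $u-u^{(0)}$ is supported on a set of times of measure at most $C\ell^{2\alpha-2}$. Hence
\[
\|u-u^{(0)}\|_{L^1_tL^2_x}\le C\ell^{(2\alpha-2-\iota)/2}.
\]
This proves $(v)$ for small $\ell$.

In case (II), take also $\gamma'=\infty$, $p'$ close to $1$, and $-1/p'<s'<2/p'+1-2\alpha$. This range is nonempty because $\alpha<2$. Then $Z_n\le C2^{-n\sigma'}$, so $u^{(n)}$ converges uniformly in $B^{s'}_{p',1}$. Consecutive iterates have no common jump time, so the limit is continuous. The other pairs $(s',p')$ in $(ii)$ follow by embedding.

{\bf Step 4: singular times and support.} Let $\mathscr B$ be the intersection over $n$ of the nested compact sets $\bigcup_iI_i$. Near any $t\notin\mathscr B$ the sequence $u^{(n)}$ is eventually constant and has no jump. This completes $(ii)$.

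Let $e=\eta$ in case (I), and $e=\kappa/2\alpha+\eta$ in case (II). Each step multiplies $\sum_i|I_i|^e$ by at most $3\lambda^{-2\alpha\eta}+2^{-2\alpha\eta}<1$. This proves $(iii)$. Finally, the temporal support of $u^{(0)}$ and the intervals of its nonzero jumps lie within $C\ell^\vartheta$ of the temporal support of $\tilde u$. This proves $(iv)$. \done

\noindent{\bf Proof of Corollary \ref{cor}.} After a Galilean transformation, $u_0$ is mean-free. Let $f$ be smooth, divergence-free and mean-free, supported in $(T/2,T)$, with $\|f\|_{L^1_tL^2_x}=1$. For $j\in\mathbb N$, apply Theorem \ref{main} on $[T/2,T]$ to $u_L+jf$ with $\varepsilon_*=\frac13$. Extend the resulting solution by $u_L$ on $[0,T/2]$. These solutions are distinct by $(v)$. \done

\noindent{\bf Proof of Theorem \ref{whole}.} $(a)$ Take $u_*$ from \eqref{ustar}, with $n$ and $\mathsf M$ as in Lemma \ref{unstable}. The difference $u_0-u_{*0}$ has two parts. The first is $(\chi-1)u_{*0}$, which is bounded and vanishes on $B_{1/8}$. The second is the sum of the translates of $\chi u_{*0}$ by nonzero lattice vectors. Here $\chi u_{*0}$ is the perpendicular gradient of an integrable function supported in $\overline{B_{1/4}}$. By Lemma \ref{kernel}, $v_0$ is bounded on $(0,1]\times Q_0$ and is $O(t)$ on $B_{1/16}$. So Lemma \ref{local} gives a continuum of solutions with the stated pointwise bound.

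The field $u_{*0}$ is the real part of a homogeneous distribution of degree $1-2\alpha+in$ that is smooth away from the origin. Its Littlewood-Paley pieces are therefore real parts of rescalings of one Schwartz function. Hence $u_0\in B^{2/p+1-2\alpha}_{p,\infty}$ for all $p$, and Lemma \ref{allspaces} applies.

$(b)$ Let $\mathsf v=u_L(t_*,0)$. The smooth datum $u_L(t_*)-\mathsf v$ vanishes at the origin, so its linear evolution is $O(\|z\|)$. Apply Lemmas \ref{local} and \ref{allspaces} to this datum, with $u_*$ from Lemma \ref{zero}, and call the solution $u'$. Define
\[
u(t,x)=\mathsf v+u'\big(t-t_*,\,x-(t-t_*)\mathsf v\big)\quad\text{for }t>t_*,
\]
and $u=u_L$ for $t\le t_*$. The blow-up rate follows because $u'-u_*$ is bounded on $Q_0$ and $U\ne0$. \done

\begin{appendices}
\section{Analytic tools}\label{AppA}
Here $1\le\alpha\le2$, and the constants in Lemma \ref{kernel} are uniform in $\alpha$.

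\begin{Lemma}\label{kernel}
For $z=(t,x)$ with $t>0$, and $i,j\ge0$,
\[
|\partial_t^i\nabla^jK_t(x)|\le C\|z\|^{-3-j-2\alpha i},\qquad |\partial_t^i\nabla^jG_t(x)|\le C\|z\|^{-2-j-2\alpha i},
\]
and $|\nabla^jG_t(x)|\le Ct\|z\|^{-2-j-2\alpha}$. The bounds for $G$ hold on $\R^4$ with $-2$ replaced by $-4$. In particular $\|K_t\|_{L^1}\le Ct^{-1/2\alpha}$, and $|G_t(x)|\le Ck(z)$ for $t\le1$.
\end{Lemma}
\pf Let a symbol be smooth away from $0$ and homogeneous of degree $e\ge0$. Multiply it by $e^{-t|\xi|^{2\alpha}}$ and localize to $|\xi|\sim N$. The kernel of this piece is at most $C_LN^{2+e}e^{-ctN^{2\alpha}}(1+N|x|)^{-L}$ for every $L$. Summing over dyadic $N$ gives the first two bounds. The third follows from the second, by integrating $\partial_t\nabla^jG$ from time $0$ when $|x|\ge t^{1/2\alpha}$. \done

\begin{Lemma}\label{conv}
Let $\alpha<2$ and $z,z',z''\in\Sigma=[0,1]\times\R^2$. Put $\tilde k(z)=\min\{\|z\|^{-\kappa},\|z\|^{-3}\}$. Then $\int_\Sigma k(z-y)\,dy\le C$, and
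\begin{gather*}
k(z-y)k(y-z')\le8k(z-z')\big(k(z-y)+k(y-z')\big),\\
\int_\Sigma k(z-y)k(y-z')\,dy\le C\tilde k(z-z'),\\
\int_\Sigma k(z-y)k(y-z')k(y-z'')\,dy\le C\big(k(z-z')+k(z-z'')\big)\tilde k(z'-z'').
\end{gather*}
\end{Lemma}
\pf The spatial integral of $k(t,\cdot)$ is $C|t|^{-1/2\alpha}$, which gives the first claim. The first displayed bound follows from the triangle inequality for $\|\cdot\|$. Integrating it gives the second bound with $\|z-z'\|^{-3}$. The bound with $\|z-z'\|^{-\kappa}$ follows by scaling, since $3<2+2\alpha<6$.

For the last bound we may assume $\|z-z''\|\ge\|z-z'\|$, so that $\|z-z''\|\ge\frac12\|z'-z''\|$. Apply the first bound to $k(z-y)k(y-z')$, and then the second. \done

\begin{Lemma}\label{reg}
Let $u$ be a periodic mild solution on $[t_1,t_2]$, with $t_2-t_1\le3$ and $|u|\le B$. Then $u$ is smooth for $t>t_1$, and
\[
\|u(t_2)\|_{C^j}\le C(j,B,t_2-t_1),\qquad \sup_t\|u(t)\|_{C^j}\le C(j,B,\|u(t_1)\|_{C^j}).
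\]
The constants do not depend on the period.
\end{Lemma}
This is the standard regularity of bounded mild solutions. It follows by differentiating the integral equation and using $\|K_t\|_{L^1}+\|\nabla G_t\|_{L^1}\le Ct^{-1/2\alpha}$.

\begin{Lemma}\label{interp}
Let $w=\cD\Psi$ on $\T^2$ and $0<\ell\le1$. Suppose that $\|\Psi\|_{L^1}\le\mu\ell^\kappa$ and $\|\nabla^jw\|_{L^\infty}\le C_j\ell^{1-2\alpha-j}$ for all $j\ge0$. Then, for $1<p\le\infty$ and $s>-1/p$,
\[
\|w\|_{B^s_{p,1}}\le C\mu^{1/p}\ell^{1-2\alpha+2/p-s}.
\]
The same bound holds in $W^{s,p}$ for all $s\ge0$.
\end{Lemma}
\pf The piece of $w$ at frequency $N$ is at most $CN\mu\ell^\kappa$ in $L^1$. It is at most $C_j\ell^{1-2\alpha}(1+N\ell)^{-j}$ in $L^\infty$. Its $L^p$ norm is thus at most
\[
C_j\mu^{1/p}\ell^{1-2\alpha+2/p}(N\ell)^{1/p}(1+N\ell)^{-j(1-1/p)}.
\]
Take $j$ large, multiply by $N^s$ and sum over dyadic $N$. The remaining case $W^{0,\infty}$ is a hypothesis. \done

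\section{$L^2_{t,x}$ weak solutions for $\alpha\ge2$}\label{AppB}
We prove Theorem \ref{uniq}. Let $u$ be a weak solution, and put $w=u-u_L$ and $a=u+u_L$. Then
\[
w=-\cS(aw),\qquad a=2e^{-tA}u_0+\cS F,\qquad F=-u^2-u_L^2\in L^1_{t,x}.
\]
It suffices to prove $w=0$ on some interval $(0,\tau)$. Indeed, if $u=u_L$ up to a time $t'$, then both are weak solutions from $t'$ on, with datum $u_L(t')\in L^2$. Below, $\tau\le1$ and $\|\cdot\|_p$ is the norm of $L^p((0,\tau)\times\T^2)$.

Let $\alpha>2$. By Plancherel's theorem, $e^{-tA}\cD$ maps $L^1(\T^2)$ to $L^2(\T^2)$ with norm at most $Ct^{-1/\alpha}$. This is square integrable near $0$. So $\|w\|_2\le C\|a\|_2\|w\|_2$, and $w=0$ for small $\tau$.

Now let $\alpha=2$ and $\Sigma=(0,\tau)\times\R^2$. Write $K(t,x)=K_t(x)$, with $K=0$ for $t\le0$, and
\[
\cS^*g(z)=\int_\Sigma K(y-z)^Tg(y)\,dy,\qquad \varepsilon_\tau=\|a\|_2+\|F\|_1+\tau^{1/2}\|u_0\|_{L^2}.
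\]

\begin{Lemma}\label{dual}
If $g\in L^2$ and $b=\cS^*g\in L^\infty$, then $\|\cS^*(\bar ab)\|_\infty\le C\varepsilon_\tau(\|g\|_2+\|b\|_\infty)$.
\end{Lemma}
\pf Fix $z\in\Sigma$ with $\int_\Sigma k(y-z)|a(y)|\,dy<\infty$, which holds for almost every $z$. For $j\ge0$ let
\[
A_j=\{y\in\Sigma:2^{-j-1}<\|y-z\|\le2^{-j}\}.
\]
Then $|A_j|\le C2^{-6j}$, and $|K(y-z)|\le C2^{3j}$ on $A_j$. For $y=(t,x)$ and $\|y\|\ge4\|e\|$, Lemma \ref{kernel} gives
\begin{equation}\label{diff}
|K(y-e)-K(y)|\le Ck(y)\big(\|e\|/\|y\|+\mathbf 1_{|t|\le\|e\|^4}\big).
\end{equation}
The last term accounts for the jump of $K$ at $t=0$. Consequently,
\begin{equation}\label{diff2}
\|K(\cdot-z')-K(\cdot-z)\|_{L^2(A_j)}\le C2^j\|z-z'\|\qquad\text{if }8\|z-z'\|\le2^{-j}.
\end{equation}
The region $\|y-z\|>\frac18$ contributes at most $C\|a\|_2\|b\|_\infty$ to $\cS^*(\bar ab)(z)$. On $A_j$, $j\ge3$, we write $b=(b-b_j)+b_j$, where $b_j$ is the mean of $b$ over $A_j$.

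{\bf Step 1: the oscillation of $b$.} Let $g_i=\mathbf 1_{A_i}g$. For $i\ge j-2$, Young's and H\"older's inequalities give
\[
\|\cS^*g_i\|_{L^2(A_j)}\le C\|k\|_{L^{3/2}(\|y\|\le2^{3-j})}\|g_i\|_{L^{6/5}}\le C2^{-j-2i}\|g\|_{L^2(A_i)}.
\]
For $i\le j-3$, by \eqref{diff2}, $\cS^*g_i$ differs on $A_j$ from a constant by at most $C2^{i-j}\|g\|_{L^2(A_i)}$. By \eqref{diff} and periodicity, the part of $g$ in $\{\|y-z\|>1\}$ contributes an oscillation at most $C2^{-j}\|g\|_2$. Therefore
\[
2^{3j}\|b-b_j\|_{L^2(A_j)}\le C\sum_{i\ge0}2^{-|i-j|}\|g\|_{L^2(A_i)}+C2^{-j}\|g\|_2 .
\]
The right side is square summable in $j$, with norm at most $C\|g\|_2$. By the Cauchy-Schwarz inequality, the terms with $b-b_j$ contribute at most $C\|a\|_2\|g\|_2$.

{\bf Step 2: the means.} The terms with $b_j$ contribute at most
\[
\|b\|_\infty\sum_{j\ge3}\ \sup_{|c|=1}\Big|\int_{A_j}\big(K(y-z)c\big)\,a(y)\,dy\Big| .
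\]
We have $\|e^{-tA}u_0\|_{L^\infty}\le Ct^{-1/4}\|u_0\|_{L^2}$ and $\|K_t\|_{L^1}\le Ct^{-1/4}$. So the linear part of $a$ contributes at most $C\tau^{1/2}\|u_0\|_{L^2}$ to the sum. The part $\cS F$ contributes at most $\int_\Sigma|F(z')|\sum_jh_j(z')\,dz'$, where
\[
h_j(z')=\sup_{|c|=|c'|=1}\Big|\int_{A_j}\big(K(y-z)c\big)\big(K(y-z')c'\big)\,dy\Big| .
\]
For $z'=z$ this integral vanishes. Indeed, the spatial rotation by $\pi/2$ about $z$ preserves $A_j$ and, by \eqref{sym}, changes the sign of the integrand. Hence \eqref{diff2} gives $h_j(z')\le C2^j\|z-z'\|$ when $8\|z-z'\|\le2^{-j}$. The remaining $h_j$ sum to at most
\[
C\int_{\|y-z\|\le\min\{1,\,8\|z-z'\|\}}k(y-z)k(y-z')\,dy\le C\min\{1,k(z-z')\}.
\]
Thus $\sum_jh_j(z')\le C\min\{1,k(z-z')\}$. By periodicity, the part $\cS F$ contributes at most $C\|F\|_1$. \done

Let $\mathcal Y$ be the Banach space of all $g\in L^2$ with $\cS^*g\in L^\infty$, normed by $\|g\|_2+\|\cS^*g\|_\infty$. By Lemma \ref{dual}, the map $g\mapsto\bar a\,\cS^*g$ has norm at most $C\varepsilon_\tau<1$ on $\mathcal Y$ for small $\tau$. Every bounded $f$ lies in $\mathcal Y$, so $f=g+\bar a\,\cS^*g$ for some $g\in\mathcal Y$. For the pairing $\langle f,g\rangle=\re\iint f\bar g$ we obtain
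\[
\langle w,f\rangle=\langle w,g\rangle+\langle aw,\cS^*g\rangle=\langle w+\cS(aw),g\rangle=0 .
\]
The second equality is justified by mollifying $aw$ in space, because $aw\in L^1$, $\cS(aw)\in L^2$ and $\cS^*g\in L^\infty$. Hence $w=0$ on $(0,\tau)$, and Theorem \ref{uniq} follows. \done
\end{appendices}

\begin{thebibliography}{99}\small
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier-Stokes equations, Ann. of Math. 196 (2022).
\bibitem{ABC2} D. Albritton, E. Bru\'e, M. Colombo, Gluing non-unique Navier-Stokes solutions, Ann. PDE 9 (2023).
\bibitem{AGKR} D. Albritton, J. Guillod, M. Korobkov, X. Ren, Forward self-similar solutions to the 2D Navier-Stokes equations, arXiv:2601.03161.
\bibitem{BC} T. Binz, M. P. Coiculescu, Homothetic self-similar solutions to the incompressible Navier-Stokes equations, arXiv:2607.12159.
\bibitem{BCV} T. Buckmaster, M. Colombo, V. Vicol, Wild solutions of the Navier-Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1, J. Eur. Math. Soc. 24 (2022).
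\bibitem{BV} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier-Stokes equation, Ann. of Math. 189 (2019).
\bibitem{CLY} Z. Chen, S. Liu, Z. Yin, Non-uniqueness for the hyperdissipative Navier-Stokes equations with arbitrarily small subcritical data, arXiv:2605.29934.
\bibitem{CDP} A. Cheskidov, M. Dai, S. Palasek, Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations, arXiv:2511.09556.
\bibitem{CH} A. Cheskidov, H. Hou, On non-uniqueness of mild solutions and stationary singular solutions to the Navier-Stokes equations, arXiv:2603.03666.
\bibitem{CL22} A. Cheskidov, X. Luo, Sharp nonuniqueness for the Navier-Stokes equations, Invent. Math. 229 (2022).
\bibitem{CL23} A. Cheskidov, X. Luo, $L^2$-critical nonuniqueness for the 2D Navier-Stokes equations, Ann. PDE 9 (2023).
\bibitem{CP} M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data, Invent. Math.; arXiv:2503.14699.
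\bibitem{Delort} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, J. Amer. Math. Soc. 4 (1991).
\bibitem{DL} L. Du, X. Li, Sharp non-uniqueness for the 2D hyper-dissipative Navier-Stokes equations, arXiv:2407.06880.
\bibitem{FJR} E. B. Fabes, B. F. Jones, N. M. Rivi\`ere, The initial value problem for the Navier-Stokes equations with data in $L^p$, Arch. Rational Mech. Anal. 45 (1972).
\bibitem{HW} A. Haraux, F. B. Weissler, Non-uniqueness for a semilinear initial value problem, Indiana Univ. Math. J. 31 (1982).
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations, arXiv:2611.06117.
\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang, Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation, arXiv:2509.25116.
\bibitem{Howard} L. N. Howard, Note on a paper of John W. Miles, J. Fluid Mech. 10 (1961).
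\bibitem{Isett} P. Isett, A proof of Onsager's conjecture, Ann. of Math. 188 (2018).
\bibitem{JS} H. Jia, V. \v{S}ver\'ak, Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?, J. Funct. Anal. 268 (2015).
\bibitem{LT} X. Li, Z. Tan, Non-uniqueness of weak solutions to 2D generalized Navier-Stokes equations, arXiv:2405.20754.
\bibitem{LQZZ} Y. Li, P. Qu, Z. Zeng, D. Zhang, Sharp non-uniqueness for the 3D hyperdissipative Navier-Stokes equations: above the Lions exponent, arXiv:2205.10260.
\bibitem{Lions} J.-L. Lions, Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires, Dunod, Paris, 1969.
\bibitem{LM} P.-L. Lions, N. Masmoudi, Uniqueness of mild solutions of the Navier-Stokes system in $L^N$, Comm. Partial Differential Equations 26 (2001).
\bibitem{MS} F. Mengual, M. Solera, Sharp nonuniqueness for the forced 2D Navier-Stokes and dissipative SQG equations, arXiv:2601.00331.
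\bibitem{MeS} L. D. Meshalkin, Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, J. Appl. Math. Mech. 25 (1961).
\bibitem{MNY} C. Miao, Y. Nie, W. Ye, Non-uniqueness of smooth solutions to the Navier-Stokes equations on torus $\T^2$, arXiv:2602.19074.
\bibitem{MiS} T. Miyakawa, M. E. Schonbek, On optimal decay rates for weak solutions to the Navier-Stokes equations in $\R^n$, Math. Bohem. 126 (2001).
\bibitem{NiS} W.-M. Ni, P. Sacks, Singular behavior in nonlinear parabolic equations, Trans. Amer. Math. Soc. 287 (1985).
\bibitem{Shn} A. Shnirelman, On the nonuniqueness of weak solution of the Euler equation, Comm. Pure Appl. Math. 50 (1997).
\bibitem{Vishik} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.
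\end{thebibliography}
\end{document}
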